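\documentclass[10pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{Stability and instability of self--similar solutions for semilinear wave
equations at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $\psi_{tt}-\Delta\psi=|\psi|^{p-1}\psi$ in three space dimensions, for
all real $p\geq3$ and without symmetry assumptions. We show that the fundamental
self--similar solution is orbitally stable in the scaling critical Sobolev space,
but not asymptotically stable: for a generic small perturbation, every Lorentz
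boost of this solution occurs as a blow up limit at one and the same point.
Asymptotic stability holds in the critical Besov space with summation index $1$
and fails for every larger index. The proof is a Lorentz invariant iteration over
scales.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

This paper concerns the focusing wave equation
\begin{equation}
\label{eq_wave}
\psi_{tt}-\Delta\psi=F(\psi):=|\psi|^{p-1}\psi
\end{equation}
for real--valued $\psi$ on $\R^{1+3}$ and real $p\geq3$. Set
$$ \alpha:=\frac{2}{p-1},\qquad c_p:=(\alpha(\alpha+1))^{\alpha/2},\qquad
s_p:=\frac32-\alpha,\qquad q:=2(p-1). $$
Eq.~\eqref{eq_wave} has the solution $\psi^T(t,x)=c_p(T-t)^{-\alpha}$, known as
the \emph{fundamental self--similar solution} or ODE blow up. Numerical evidence
\cite{BCT} suggests that it describes generic singularities.

Donninger \cite{D10} proved its nonlinear stability for odd $p$ and radial
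perturbations that are small in a Sobolev norm of high order, after a correction
of the data by the mode associated with time translation. Donninger and
Sch\"orkhuber lowered the regularity \cite{DS12,DS14} and treated nonradial
perturbations in $H^2\times H^1$ for $p>3$ \cite{DS16}. Ostermann \cite{O24}
covered all $p>1$ and all dimensions $d$ in $H^k\times H^{k-1}$ with integer
$k>d/2$. Kadar and Li \cite{KL} proved stability of the whole blow up surface at
high regularity. Merle and Zaag worked in the energy space, in one dimension
\cite{MZ07} and for subconformal powers \cite{MZ15,MZ16}, which here means $p<3$.
In all these nonradial results the solution converges to a single Lorentz boost
of $\psi^T$.

The natural topology for the problem is the scaling critical one,
$H^{s_p}\times H^{s_p-1}$, where Eq.~\eqref{eq_wave} is locally well--posed for
$p\geq3$ \cite{LS}. Stability in this topology was proved by Donninger \cite{D17}
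for $p=5$, and in other dimensions by Donninger and Rao \cite{DR} and Wallauch
\cite{W23,W24}. These theorems assume radial symmetry, and in three dimensions
they cover only $p=5$. We determine what happens in three dimensions for every
$p\geq3$ and without symmetry.

\subsection{Overview}

We add a perturbation $\mb g$ to the data of $\psi^1$ and denote by $t=T(x)$ the
blow up surface of the resulting solution. Distances between solutions are measured in
the scale invariant spacetime norm $L^q$, in which $\psi^T$ diverges
logarithmically on a backward lightcone. Our results, stated in full in
Sec.~\ref{sec_main}, are as follows.
\begin{enumerate}
\item If $\mb g$ is small in $H^{s_p}\times H^{s_p-1}$, then $T$ is uniformly
close to $1$. In the backward lightcone of each blow up point, the solution
differs by a small $L^q$ function from a boost of $\psi^T$ whose velocity varies
slowly with the scale. If $\mb g$ is even about that point, the velocity is zero
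(Theorem~\ref{thm_orb}).
\item If $\mb g$ is small in $B^{s_p}_{2,1}\times B^{s_p-1}_{2,1}$, or in any
Sobolev space above the critical one, then $T\in C^1$ and the velocity converges
to $\nabla T$ (Theorem~\ref{thm_as}).
\item For generic small $\mb g$ in $B^{s_p}_{2,r}\times B^{s_p-1}_{2,r}$,
$1<r\leq2$, the velocity at a given point accumulates at \emph{every} point of
the unit ball, and the blow up point is characteristic
(Theorem~\ref{thm_inst}).
\end{enumerate}
The case $r=2$ is the critical Sobolev space. Thus the asymptotic stability known
for radial or smoother data does not extend to it, not even for the quintic
equation in the energy space.

There is a heuristic explanation. To first order, $T-1$ is $1+\alpha$ derivatives
smoother than $g_1$, so that $\nabla T\in B^{3/2}_{2,r}(\R^3)$. This space consists
of bounded functions only if $r=1$.

Since the velocity may approach the speed of light, all estimates have to be
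Lorentz invariant. We write $\psi=v+w$, where $v$ is the small solution with data
$\mb g$. We control $v$ in a Lorentz invariant norm that contains no derivatives
and is built from integrals over lightcones. The remainder $w$ then lies in a
subcritical Lebesgue space, where the linearized flow contracts apart from the
four symmetry modes. We remove these modes by passing to a smaller cone with a
new center and a new Lorentz frame, and we repeat this step indefinitely.

\subsection{Additional remarks}

Several ideas come from earlier work. The viewpoint that the only obstructions
to decay are symmetry modes is that of \cite{D10,DS16}. Splitting off a rough
small part was used for randomized radial data by Bringmann \cite{Br}. Positivity
of the three--dimensional fundamental solution underlies the work of Caffarelli
and Friedman \cite{CF} on $C^1$ blow up surfaces, and it is used together with
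Kato type norms in \cite{BG,BS}. Our iteration is modelled on improvement of
flatness arguments from elliptic regularity theory. A modulation parameter that
fails to converge was found for harmonic map heat flow by Gustafson, Nakanishi
and Tsai \cite{GNT}.

We do not treat other dimensions. We estimate a spacetime norm rather than
Sobolev norms on time slices, and for smooth data the decay rates in
\cite{D10,O24} are better than ours. The regularity $s_p$ cannot be lowered.
Indeed, gluing the data of $-\psi^\lambda$ into a ball of radius $2\lambda$ is a
perturbation of size $O(\lambda^{s_p-s})$ in $H^s\times H^{s-1}$, $0\leq s<s_p$,
and it causes blow up at time $\lambda$.

\subsection{Notation}

Points of $\R^{1+3}$ are written $z=(t,x)$, and $\B^3$ is the open unit ball of
$\R^3$. Functions on subsets of $\R^{1+3}$ are extended by zero, and
$\|\cdot\|_m$ is the norm of $L^m(\R^{1+3})$. With the inhomogeneous
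Littlewood--Paley projections $P_j$, $j\geq0$, and $\mb g=(g_1,g_2)$ we put
$$ \mu_j:=2^{js_p}\|P_jg_1\|_{L^2}+2^{j(s_p-1)}\|P_jg_2\|_{L^2},\qquad
\|\mb g\|_{\mc B^r}:=\|(\mu_j)\|_{\ell^r}. $$
Thus $\mc B^r=B^{s_p}_{2,r}\times B^{s_p-1}_{2,r}(\R^3)$ and
$\mc B^2=H^{s_p}\times H^{s_p-1}$. We set
$\mc U:=\{\|\mb g\|_{\mc B^2}<\delta\}$, where $\delta=\delta(p)>0$ is small.
We use exponents $q_-<q<q_+\leq\bar q$, given by
$$ (q_-,q_+,\bar q):=\left(\max\{4,\tfrac23q\},\,2q,\,\infty\right)
\mbox{ if }p>3,\qquad (q_-,q_+,\bar q):=\left(\tfrac72,5,5\right)\mbox{ if }p=3. $$
Note that $\alpha=4/q$ and $\alpha-4/q_+\geq\alpha/5$. Implicit constants depend
only on $p$ unless indicated otherwise. The letter $\sigma$ denotes a positive
constant that depends on $p$ and may decrease from line to line.

\section{Derivation of the equations}

\subsection{Solutions and the blow up surface}

The retarded solution of the inhomogeneous wave equation is
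$$ Ef(t,x):=\frac1{4\pi}\int_{\R^3}f(t-|y|,x-y)\frac{dy}{|y|}. $$
The operator $E$ is positive and commutes with translations and orthochronous
Lorentz transformations. The kernel of $E^2$ is $\frac1{8\pi}1_{\{t>|x|\}}$.
We use the estimate of Harmse and Oberlin \cite{H,Ob},
\begin{equation}
\label{eq_HO}
\|Ef\|_m\lesssim_m\|f\|_{\tilde m},\qquad \tfrac1{\tilde m}=\tfrac1m+\tfrac12,
\quad 3<m<6.
\end{equation}
Let $u_{\mb g}$ be the free wave with data $\mb g$ at $t=0$, restricted to
$S:=(0,2)\times\R^3$. We also use the following Strichartz estimates
\cite{LS,KT}:
\begin{align}
\|u_{\mb g}\|_m&\lesssim_m\|\mb g\|_{H^s\times H^{s-1}},
&&s=\tfrac32-\tfrac4m,\quad4\leq m<\infty,\label{eq_S1}\\
\|P_ju_{\mb g}\|_{L^{m_1}_tL^{m_2}_x}&\lesssim_{m_1,m_2}
2^{j(\alpha-1/m_1-3/m_2)}\mu_j,
&&\tfrac1{m_1}+\tfrac1{m_2}\leq\tfrac12,\quad m_1>2,\label{eq_S2}\\
\|Ef\|_{L^{m_1}_tL^{m_2}_x}&\lesssim_{m_1}\|f\|_{L^{m_2'}_tL^{m_1'}_x},
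&&\tfrac1{m_1}+\tfrac1{m_2}=\tfrac12,\quad2<m_1<\infty.\label{eq_S3}
\end{align}

We consider Eq.~\eqref{eq_wave} with data $(c_p,\alpha c_p)+\mb g$ at $t=0$, and
we write $\psi_{\rm free}$ for the free wave with these data. Put
$\Gamma(t_0,x_0):=\{0<t<t_0-|x-x_0|\}$. Let $\Omega\subset\{t>0\}$ be bounded and
contain $\Gamma(z)$ for each $z\in\Omega$. A \emph{solution} in $\Omega$ is a
function $\psi\in L^q(\Omega)$ with
$$ \psi=\psi_{\rm free}+E(1_\Omega F(\psi))\quad\mbox{a.e. in }\Omega. $$
Solutions are unique. Indeed, the difference $f$ of two of them lies in $L^4$ and
satisfies $|f|\leq E(W|f|)$ with $W\in L^2$. Hence \eqref{eq_HO} with $m=4$ gives
$f=0$ on successive time intervals on which $W$ is small. In particular, our
solutions agree with classical solutions and with those of \cite{LS}. We define
$T(x)=T_{\mb g}(x)$ as the supremum of all $t$ for which there is a solution in
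$\Gamma(t,x)$. The function $T$ is $1$--Lipschitz, and the solutions fit together
to the maximal solution $\psi$ on $\{0<t<T(x)\}$.

\subsection{Symmetries}

Let $z_*=(T(x_*),x_*)$. For $\beta\in\B^3$ put $\gamma(\beta):=(1-|\beta|^2)^{-1/2}$ and
$$ \ell_\beta(t,x):=\gamma(\beta)\big(T(x_*)-t+\beta\cdot(x-x_*)\big),\qquad
\psi_\beta:=c_p\ell_\beta^{-\alpha}. $$
The $\psi_\beta$ are the boosts of the fundamental self--similar solution that
blow up at $z_*$. We equip $\B^3$ with the Lorentz invariant hyperbolic metric,
$\cosh\dist(\beta,\beta')=\gamma(\beta)\gamma(\beta')(1-\beta\cdot\beta')$.
Passing to the frame in which $\beta=0$ shows that
\begin{equation}
\label{eq_log}
|\log\ell_\beta-\log\ell_{\beta'}|\leq\dist(\beta,\beta')\quad\mbox{in }\Gamma(z_*).
\end{equation}
The distance from $\psi$ to $\psi_\beta$ at scale $\lambda$ is
$$ \mc E(\beta,\lambda):=
\|\psi-\psi_\beta\|_{L^q(\Gamma(z_*)\cap\{\lambda<T(x_*)-t<2\lambda\})}. $$
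For $\beta\neq\beta'$ and small $\lambda$, the same norm of
$\psi_\beta-\psi_{\beta'}$ is a positive constant.

A \emph{chart} is a map $\Lambda z=z_0+\lambda Lz$ with $\lambda>0$ and $L$ a proper
orthochronous Lorentz matrix. We call $z_0$ its center and $\lambda$ its scale.
Its velocity $\beta$ is defined by $L(1,0)=\gamma(\beta)(1,\beta)$. The action
$\Lambda^*f:=\lambda^\alpha f\circ\Lambda$ commutes with $f\mapsto EF(f)$, and
\begin{equation}
\label{eq_scale}
\|\Lambda^*f\|_m=\lambda^{\alpha-4/m}\|f\|_m.
\end{equation}

\section{Formulation as a local integral equation}

\subsection{The small solution}

For $p>3$ we define
$$ \|f\|_X:=\|f\|_q+\big\|E(|f|^{p-1})\big\|_\infty^{1/(p-1)},\qquad
[W]:=\|W\|_2+\big\|E|W|\big\|_\infty,\qquad Z:=L^{q_-}. $$
For $p=3$ we put $X:=L^4$, $[W]:=\|W\|_2$ and $Z:=L^{14/3}_tL^{7/2}_x$.
In both cases $X$ is a Banach space, $[|f|^{p-1}]\simeq\|f\|_X^{p-1}$, and
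$\|\Lambda^*f\|_X=\|f\|_X$ for every chart.

\begin{lemma}
\label{lem_pot}
Let $Y$ be $X$, $Z$, or $L^m$ with $q_-\leq m\leq\bar q$. Then
$\|E(Wf)\|_Y\lesssim[W]\|f\|_Y$.
\end{lemma}

\begin{proof}
For $p=3$ this follows from H\"older's inequality, \eqref{eq_HO} and
\eqref{eq_S3}. Let $p>3$. The case $Y=L^\infty$ is clear. Since $E$ is positive,
H\"older's inequality gives
$$ |E(Wf)|^\kappa\leq[W]^{\kappa-1}E(|W||f|^\kappa),\qquad\kappa\geq1. $$
For $Y=L^m$ with $4\leq m<\infty$ we take $\kappa=m/4$ and use
$E:L^{4/3}\to L^4$. For $Y=X$ we also take $\kappa=p-1$ and apply $E$ once more.
As $E^2$ has a bounded kernel,
$$ E(|E(Wf)|^{p-1})\lesssim[W]^{p-2}\big\||W||f|^{p-1}\big\|_1
\leq[W]^{p-1}\|f\|_q^{p-1}. \qedhere $$
\end{proof}

\begin{lemma}
\label{lem_kato}
We have $\|u_{\mb g}\|_X\lesssim\|\mb g\|_{\mc B^2}$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app_kato}.
\end{proof}

\begin{proposition}
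\label{prop_v}
For $\mb g\in\mc U$ the equation $v=u_{\mb g}+1_SEF(v)$ has a solution $v_{\mb g}$
with $\|v_{\mb g}\|_X\lesssim\|\mb g\|_{\mc B^2}$, unique among small elements of
$X$. For $Y$ as in Lemma~\ref{lem_pot} and $\mb g,\tilde{\mb g}\in\mc U$,
\begin{equation}
\label{eq_lip}
\|v_{\mb g}-v_{\tilde{\mb g}}\|_Y\lesssim\|u_{\mb g-\tilde{\mb g}}\|_Y.
\end{equation}
Moreover, for every ball $Q\subset\R^{1+3}$ of radius $\lambda$,
\begin{equation}
\label{eq_env}
\lambda^{\alpha-4/q_-}\|v_{\mb g}\|_{L^{q_-}(Q)}\lesssim
\sum_{j\geq0}\min\{2^j\lambda,(2^j\lambda)^{-1}\}^\sigma\mu_j.
\end{equation}
\end{proposition}

\begin{proof}
We have $F(v)-F(\tilde v)=W(v-\tilde v)$ with
$[W]\lesssim\|v\|_X^{p-1}+\|\tilde v\|_X^{p-1}$. Hence Lemmas~\ref{lem_pot} and
\ref{lem_kato} give $v_{\mb g}$ by contraction. Furthermore,
$v_{\mb g}-v_{\tilde{\mb g}}=(I-1_SEW)^{-1}u_{\mb g-\tilde{\mb g}}$, and the Neumann
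series converges both in $X$ and in $Y$. This is \eqref{eq_lip}.

With $W=|v_{\mb g}|^{p-1}$ we have $v_{\mb g}=\sum_jv^j$, where
$v^j:=(I-1_SEW)^{-1}P_ju_{\mb g}$. The $v^j$ inherit the bounds \eqref{eq_S2} in
$L^{q_+}$ and in $Z$. By H\"older's inequality on $Q$, the first bound gives
$\lambda^{\alpha-4/q_-}\|v^j\|_{L^{q_-}(Q)}\lesssim(2^j\lambda)^{\alpha-4/q_+}\mu_j$.
The second gives the same with the exponent $\alpha-4/q_-<0$ if $p>3$, and with
the exponent $-\frac1{14}$ if $p=3$.
\end{proof}

\subsection{The equation in a chart}

We write $s:=-t$ and define
$$ D:=\{t>-1,\ |x|<1-t\},\qquad D_\theta:=D\cap\{s>\theta/2\}, $$
$$ U:=c_ps^{-\alpha},\qquad V:=F'(U)=(\alpha+1)(\alpha+2)s^{-2},\qquad
h:=c_p(1+\alpha(1+t)). $$
Thus $h$ is the free wave with the data of $U$ at $t=-1$.

For a chart $\Lambda$ with $\Lambda D\subset S$, let
$\Sigma:=\Gamma(\Lambda(1,0))\setminus\Lambda D$ be the part of the past of
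$\Lambda D$ that lies below it. A triple $(\Lambda,v,k)$ with $v\in X$ and
$k\in L^{\bar q}(D)$ is \emph{admissible} if the solution $\psi$ exists in $\Sigma$ and
\begin{equation}
\label{eq_adm}
\Lambda^*\big[\psi_{\rm free}+E(1_\Sigma F(\psi))\big]=h+k+v-E(1_DF(v))
\quad\mbox{in }D.
\end{equation}
In this case, Duhamel's formula in $\Lambda D$, written for
$\Lambda^*\psi=v+U+\phi$, takes the form
\begin{equation}
\label{eq_phi}
\phi=k+E\big(V\phi+N_v(\phi)\big)\quad\mbox{in }D_\theta,
\end{equation}
where
$$ N_v(\phi):=1_{D_\theta}\big[F(v+U+\phi)-F(v)-F(U)-V\phi\big]. $$
For every $x_*$, the \emph{initial triple}
\begin{equation}
\label{eq_init}
(\Lambda_0,\Lambda_0^*v_{\mb g},0),\qquad\Lambda_0z:=(1,x_*)+z,
\end{equation}
is admissible. Moreover, if $(\Lambda,v,k)$ is admissible and $v\in L^{\bar q}(D)$,
then so is
\begin{equation}
\label{eq_absorb}
\big(\Lambda,\,0,\,k+1_D[v-E(1_DF(v))]\big).
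\end{equation}

\subsection{Properties of the nonlinearity}

We use Eq.~\eqref{eq_phi} in $L^m$ for $m\in\{q_+,\bar q\}$. The size of $v$ is
measured by
$$ |v|_{q_+}:=\|v\|_{L^{q_-}(D_\theta)},\qquad|v|_\infty:=\|1_{D_\theta}v\|_X. $$
Since $D$ is bounded and $E1_D\in L^\infty$, H\"older's inequality yields
\begin{equation}
\label{eq_local}
|v|_m\lesssim\|v\|_X,\qquad[1_Df]\lesssim\|f\|_X,\qquad
\|1_Df\|_X\lesssim\|f\|_{L^{\bar q}(D)}.
\end{equation}

\begin{lemma}
\label{lem_N}
Let $m\in\{q_+,\bar q\}$, $\phi,\tilde\phi\in L^{\bar q}(D_\theta)$ and
$\|v\|_X+\|\phi\|_{\bar q}+\|\tilde\phi\|_{\bar q}\leq\epsilon\leq1$. Then
$$ \big\|E|N_v(0)|\big\|_{L^m(D)}\lesssim_\theta|v|_m,\qquad
\big\|E|N_v(\phi)-N_v(\tilde\phi)|\big\|_{L^m(D)}
\lesssim_\theta\epsilon\|\phi-\tilde\phi\|_m. $$
If $\|v_i\|_X\leq1$ and $v_i\to v$ in measure on $D$, then
$E|N_{v_i}(\phi)-N_v(\phi)|\to0$ in $L^{q_+}(D)$.
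\end{lemma}

\begin{proof}
We have $|N_v(0)|\lesssim_\theta1_{D_\theta}(|v|+|v|^{p-1})$. For $p=3$ the first
bound follows from $E:L^{10/7}\to L^5$. For $p>3$ put
$f:=E(1_{D_\theta}|v|^{p-1})\leq1$. H\"older's inequality gives
$E|N_v(0)|\lesssim_\theta f^{1/(p-1)}$. It remains to note that
$\|f\|_\infty\leq|v|_\infty^{p-1}$, that
$\|f\|_4\lesssim\|v\|_{L^{2q/3}(D_\theta)}^{p-1}$, and that $4(p-1)=q_+$.

In $D_\theta$ we have $|F'(U+f)-F'(U)|\lesssim_\theta|f|+|f|^{p-1}$. Thus
$|N_v(\phi)-N_v(\tilde\phi)|\leq W|\phi-\tilde\phi|$ with
$[W]\lesssim_\theta\epsilon$ by \eqref{eq_local}, and Lemma~\ref{lem_pot} gives the
second bound.

Finally, $N_{v_i}(\phi)-N_v(\phi)$ tends to zero in measure. It is bounded by
$W_i|U+\phi|$, where $[W_i]$ is bounded and $U+\phi\in L^{\bar q}(D_\theta)$ is
fixed. If $p=3$, Vitali's theorem gives convergence in $L^{10/7}$, which suffices.
If $p>3$, it gives convergence in $L^{4/3}$. The images under $E$ then tend to zero
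in $L^4$ and are bounded in $L^\infty$.
\end{proof}

\section{The linearized operator}

\subsection{Separation of the symmetry modes}

By $\|Ef(t)\|_{L^m_x}\leq\int_{t'<t}(t-t')\|f(t')\|_{L^m_x}dt'$ and Gronwall's
inequality, the linear equation $\phi=k+E(V\phi)$ has a unique solution
$\phi=Rk$ in each $L^m(D_\theta)$, and $R$ is bounded on this space. Time
translations and boosts generate the modes $s^{-\alpha-1}$ and $s^{-\alpha-1}x_j$.
We show that the rest of $Rk$ grows at most logarithmically. Put
$$ G(s,y):=s^{-1-\alpha}(s^2-|y|^2)_+^\alpha, $$
and for $|x_0|\leq\frac12$ define
\begin{equation}
\label{eq_ab}
\begin{pmatrix}a(k)\\ b(k)\end{pmatrix}:=A\int_0^1\!\!\int_{\R^3}
\begin{pmatrix}-G\\ \nabla_yG\end{pmatrix}(s,y-x_0)\,k(-s,y)\,dy\,\frac{ds}{s^2}.
\end{equation}
The constant $A=A(p)>0$ is determined in the next proof.

\begin{proposition}
\label{prop_lin}
Let $m\in\{q_+,\bar q\}$, $k\in L^m(D)$ and $\theta\leq\frac18$. Then
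$|a(k)|+|b(k)|\lesssim\|k\|_{q_+}$ and
$$ Rk=-\alpha c_ps^{-\alpha-1}\big(a(k)+b(k)\cdot(x-x_0)\big)+\rho,\qquad
\|\rho\|_{L^m(D_\theta\cap\{|x-x_0|<5s\})}\lesssim|\log\theta|^2\|k\|_m. $$
\end{proposition}

\begin{proof}
We first compute the Green function of $\partial_t^2-\Delta-V$. Let $\nu:=1+\alpha$,
so that $V=\nu(\nu+1)s^{-2}$. For $0<s<s'$ put
$\omega:=(s^2+s'^2-r^2)/(2ss')$. Then
$$ \omega_s^2-\omega_r^2=(\omega^2-1)s^{-2},\qquad
\omega_{ss}-\omega_{rr}=2\omega s^{-2}. $$
Hence, with the Legendre function $\mathsf P_\nu$, the function
$\mathsf P_\nu(\omega)$ is annihilated by $\partial_s^2-\partial_r^2-V$, and it
equals $1$ for $|r|=s'-s$. It is the classical Riemann function of this operator,
and $\frac12\mathsf P_\nu(\omega)1_{\{|r|<s'-s\}}$ is the retarded Green function in
one space dimension. As $V$ does not depend on $x$, we obtain the Green function in three
dimensions by applying $-\frac1{2\pi r}\partial_r$ and setting $r=|x-y|$. It is the
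kernel of $E$ plus
$$ H(s,x;s',y):=\frac{\Phi(\omega)}{4\pi ss'}1_{\{s'>s\}},\qquad
\Phi(\omega):=\mathsf P_\nu'(\omega)1_{\{\omega>1\}}. $$
Therefore $Rk=k+E(Vk)+H(Vk)$. We write $\|k(s')\|$ for the $L^m(\R^3)$ norm at
time $-s'$. The $L^m_x$ norm of $E(Vk)$ at time $-s$ is at most a constant times
$$ \int_s^1\|k(s')\|\frac{ds'}{s'}\lesssim s^{-1/m}\log(2/s)\|k\|_m. $$
So the first two terms obey the bound claimed for $\rho$.

To expand $H$, translate $x_0$ to $0$ and let $|x|<5s$ and $s'>s$. Put
$$ \zeta:=\frac{s'^2-|y|^2}{2ss'},\qquad\zeta_1:=\frac{x\cdot y}{ss'}. $$
Only $|y|\leq6s'$ matters. There we have $|\zeta_1|\leq30$ and
$|\omega-\zeta-\zeta_1|\leq12s/s'$, and also $s/s'\leq1/(2\zeta)$ if $\zeta>0$. The
exponents of Legendre's equation at infinity differ by $2\nu+1>3$, and
$\Phi(\omega)=A_1\omega^\alpha+O(\omega^{\alpha-2})$ with $A_1>0$. We claim that
$$ \big|\Phi(\omega)-A_1\big(\zeta_+^\alpha+\alpha\zeta^{\alpha-1}1_{\{\zeta>0\}}
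\zeta_1\big)\big|\lesssim\chi(\zeta):=\frac{|\zeta|^{\alpha-1}}{1+|\zeta|}. $$
For $\zeta>100$ this is Taylor's formula. For $|\zeta|\leq100$ each term can be
bounded separately, and for $\zeta<-100$ the left--hand side vanishes.

We have $\chi\in L^{m'}(\R)$, because $1/m<\alpha\leq1$ and because $\alpha<1$ if
$m=\infty$. In polar coordinates, $dy\lesssim ss'^2d\zeta$ on $|y|\leq6s'$. Thus
$\chi$ contributes to $H(Vk)$ at most a constant times
\begin{equation}
\label{eq_err}
\int_s^1\frac{(ss'^2)^{1/m'}}{ss'}\|k(s')\|\frac{ds'}{s'^2}
=s^{-1/m}\int_s^1s'^{-1-2/m}\|k(s')\|ds'\lesssim s^{-4/m}\log(2/s)\|k\|_m.
\end{equation}
The two main terms contribute
$$ \frac{A_1\nu(\nu+1)}{2^{\alpha+2}\pi}\,s^{-\alpha-1}\int_s^1\!\!\int_{\R^3}
(G-x\cdot\nabla_yG)(s',y)\,k(-s',y)\,dy\,\frac{ds'}{s'^2}, $$
and this determines $A$. The weights $s'^{-2}G$ and $s'^{-2}\nabla_yG$ are
homogeneous of degrees $\alpha-3$ and $\alpha-4$, and they lie in $L^{m'}$ on
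$\{1<s'<2\}$. Since $\alpha>4/m$, their $L^{m'}$ norms on $\{0<s'<s\}$ are
$O(s^{\alpha+1-4/m})$ and $O(s^{\alpha-4/m})$. This gives the bound on $a$ and $b$.
It also shows that extending the integral down to $s'=0$ produces an error bounded
by the right--hand side of \eqref{eq_err}. Finally, the $L^m$ norm of
$s^{-4/m}\log(2/s)$ on $\{\theta/2<s<1,\ |x|<5s\}$ is $O(|\log\theta|^2)$.
\end{proof}

\subsection{Excitation of the Lorentz modes}

A free wave that focuses at the origin changes the velocity by an amount that is
essentially independent of its frequency. This is the source of the instability.

\begin{lemma}
\label{lem_wave}
Let $x_0=0$. For every $\bar b\in\R^3$ there is a free wave $\varphi$ such that
$$ b\big(\lambda^\alpha\varphi(\lambda\,\cdot)\big)=\bar b+O(|\bar b|/\lambda),
\qquad\lambda\geq1. $$
It is $|\bar b|$ times a rotation of one fixed wave whose data have smooth Fourier
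transforms supported in $\{1\leq|\xi|\leq2\}$. Moreover,
$\|\varphi\|_m\lesssim|\bar b|$ for $q_-\leq m\leq\infty$.
\end{lemma}

\begin{proof}
The spatial Fourier transform of $G$ is a nonzero multiple of
$|\xi|^{-2-\alpha}J(s|\xi|)$, where $J(r):=\sqrt rJ_{\alpha+3/2}(r)$. This Bessel
function is bounded and satisfies $J''+J=\nu(\nu+1)r^{-2}J$. Also, $J(0)=J'(0)=0$
and $J^2+J'^2\to2/\pi$ at infinity. Hence
$$ I:=\int_0^\infty J(r)e^{ir}\frac{dr}{r^2}
=\frac1{\nu(\nu+1)}\lim_{r\to\infty}(J'-iJ)(r)e^{ir}\neq0. $$
Choose a nonzero radial $f$ with $0\leq\hat f\in C_c^\infty(\{1<|\xi|<2\})$. Let
$\varphi=\cos(t|\nabla|)\partial_1f$ if $\operatorname{Re}I\neq0$, and
$\varphi=\sin(t|\nabla|)\partial_1f$ otherwise. By homogeneity,
$b(\lambda^\alpha\varphi(\lambda\,\cdot))$ is the integral \eqref{eq_ab} for
$\varphi$, taken over $0<s<\lambda$. By Plancherel's theorem it equals, up to
$O(1/\lambda)$, a nonzero multiple of
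$$ \int\xi\,\xi_1|\xi|^{-1-\alpha}\hat f(\xi)\,d\xi\neq0. $$
Now rotate and multiply by a constant. The last claim follows from
$\|\varphi(t)\|_{L^2}\lesssim|\bar b|$,
$\|\varphi(t)\|_{L^\infty}\lesssim|\bar b|(1+|t|)^{-1}$ and $q_->3$.
\end{proof}

\section{Iteration for the nonlinear problem}

\subsection{A single step}

\begin{proposition}
\label{prop_step}
For every sufficiently small $\theta>0$ there are $\epsilon_\theta,C_\theta>0$ with
the following property. Let $(\Lambda,v,k)$ be admissible with
$\epsilon:=\|v\|_X+\|k\|_{\bar q}\leq\epsilon_\theta$. Suppose that the line
$\{x=x_*\}$ contains $\Lambda(0,x_0)$, where $|x_0|\leq\frac12$. Then, for
$m\in\{q_+,\bar q\}$:
\begin{enumerate}
\item The solution exists in $\Lambda D_\theta$, and $\Lambda^*\psi=v+U+\phi$ in
$D_\theta$ with $\|\phi\|_m\leq C_\theta(\|k\|_m+|v|_m)$.
\item There is an admissible triple $(\Lambda\Lambda',\Lambda'^*v,k')$ with
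\begin{equation}
\label{eq_contr}
\|k'\|_m\leq\theta^{\alpha/6}\|k\|_m+C_\theta|v|_m.
\end{equation}
Here $\Lambda'z=z'+\theta L'z$, where $L'$ is the boost with velocity $b(k)$,
$|z'-(0,x_0)|\lesssim\|k\|_{q_+}$, and $\Lambda z'$ lies on the line.
\item We have $\Lambda'D\subset D$, and the part $\Sigma'$ of $D\setminus\Lambda'D$
in the past of $\Lambda'(1,0)$ is contained in $D_\theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Eq.~\eqref{eq_phi} is equivalent to $\phi=R(k+EN_v(\phi))$. By Lemma~\ref{lem_N},
the right--hand side is a contraction on a ball of radius $O_\theta(\epsilon)$ in
$L^{\bar q}(D_\theta)$. The same lemma gives the first assertion and
\begin{equation}
\label{eq_quad}
\|\phi-Rk\|_{L^m(D_\theta)}+\big\|E|N_v(\phi)|\big\|_{L^m(D)}
\lesssim_\theta\epsilon\|k\|_m+|v|_m.
\end{equation}

Write $a=a(k)$ and $b=b(k)$, and set
$$ \ell':=\gamma(b)\big(a-t+b\cdot(x-x_0)\big),\qquad U':=c_p\ell'^{-\alpha}. $$
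The preimage of $\{x=x_*\}$ under $\Lambda$ is a timelike line through $(0,x_0)$.
It meets $\{\ell'=0\}$ at a point $z'$ within $O(|a|)$ of $(0,x_0)$. This defines
$\Lambda'$, and we have $\ell'\circ\Lambda'=-\theta t$ and $\Lambda'^*U'=U$. For
$\epsilon$ small compared with $\theta$, the geometry is a small perturbation of
the case $a=0$, $b=0$. Hence
$$ \Lambda'D\subset D\cap\{|t|<2\theta\},\qquad
\Sigma'\subset D_\theta\cap\{|x-x_0|<5s\}. $$

Let $\tilde h$ and $h'$ be the free waves with the Cauchy data of $U'$ on
$\{t=-1\}$ and on $\{\ell'=\theta\}$, respectively. Then $\Lambda'^*h'=h$, and
$|h-\tilde h|\lesssim|a|+|b|$ in $D$. Duhamel's formula for $U'$ gives
$h'=\tilde h+E(1_{\Sigma'}F(U'))$ in $\Lambda'D$. We now add
$E(1_{\Sigma'}F(v+U+\phi))$ to both sides of \eqref{eq_adm}. This shows that the new
triple is admissible if $k':=1_D\Lambda'^*\tilde k$, where
\begin{equation}
\label{eq_knew}
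\tilde k:=k+h-\tilde h+E\big(1_{\Sigma'}[V\phi+N_v(\phi)+F(U)-F(U')]\big).
\end{equation}
Taylor's formula and Proposition~\ref{prop_lin} give
$U'-U=Rk-\rho+O_\theta(\|k\|_{q_+}^2)$ in $D_\theta$. The bracket in
\eqref{eq_knew} therefore equals
$$ V\rho+V(\phi-Rk)+N_v(\phi)+O_\theta(\|k\|_{q_+}^2). $$
The last three terms are controlled by \eqref{eq_quad}. For the first one and
$|t|<2\theta$ we have
$$ \|E(1_{\Sigma'}V\rho)(t)\|_{L^m_x}\lesssim
\int_{\theta/2}^1\|(1_{\Sigma'}\rho)(-s)\|_{L^m_x}\frac{ds}s
\lesssim\theta^{-1/m}|\log\theta|^3\|k\|_m. $$
Integrating in $t$ and using \eqref{eq_scale}, we arrive at
$$ \|k'\|_m\leq C\theta^{\alpha-4/m}|\log\theta|^3\|k\|_m
+C_\theta(\epsilon\|k\|_m+|v|_m). $$
Since $\alpha-4/m\geq\alpha/5$, this implies \eqref{eq_contr} if first $\theta$ and
then $\epsilon_\theta$ is chosen small.
\end{proof}

\subsection{Existence up to the blow up point}

We now fix $\theta$ so small that Proposition~\ref{prop_step} applies and that
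$\vartheta:=\theta^{\alpha/6}$ satisfies $4\theta\leq\vartheta\leq\frac12$. From now
on, constants may depend on $\theta$. By \eqref{eq_contr} and the invariance of the
$X$ norm, there is a $C_0$ such that, for all small $\epsilon_0$, the conditions
$$ \|v\|_X\leq\epsilon_0,\qquad\|k\|_{\bar q}\leq C_0\epsilon_0 $$
are preserved by one step. We call such admissible triples \emph{small}. For small
$\delta$, the initial triple \eqref{eq_init} is small whenever $\mb g\in\mc U$.

Take any small triple $(\Lambda_0,v_0,k_0)$ and a line $\{x=x_*\}$ as in
Proposition~\ref{prop_step}. We iterate, with $x_0=0$ from the second step on. This
yields triples $(\Lambda_n,v_n,k_n)$ with scales $\lambda_n=\lambda_0\theta^n$,
Lorentz matrices $L_n$ and velocities $\beta_n$. Put
$$ d_n:=\vartheta^n\|k_0\|_{q_+}+\sum_{j\geq0}\vartheta^{|n-j|}
\|v_j\|_{L^{q_-}(D_\theta)}, $$
and define $\bar d_n$ in the same way with $q$ in place of $q_-$. Note that
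$d_j\leq\vartheta^{-|j-n|}d_n$, and likewise for $\bar d$.

\begin{proposition}
\label{prop_it}
For sufficiently small $\epsilon_0$ the following assertions hold.
\begin{enumerate}
\item We have
$\|k_n\|_{q_+}+\|L_n^{-1}L_{n+1}-I\|+\dist(\beta_n,\beta_{n+1})\lesssim d_n\lesssim\bar d_n$
and
$$ \|\bar d\|_{\ell^q}\lesssim\|k_0\|_{q_+}+\|v_0\|_{L^q(D)}. $$
\item The sets $\Lambda_nD$ decrease to $z_*=(T(x_*),x_*)$. The point
$\Lambda_n^{-1}z_*$ lies within $O(d_n)$ of $(0,x_0)$ if $n=0$, and of the origin if
$n\geq1$.
\item The sets $O_n:=\Gamma(z_*)\cap\Lambda_nD_\theta$ cover
$\Gamma(z_*)\cap\Lambda_0D$. In $O_n$ we have $\ell_{\beta_n}\simeq\lambda_n$, and
$\|\psi-\psi_{\beta_n}\|_{L^q(O_n)}\lesssim\bar d_n$.
\item For $n\geq1$ and $|x-x_*|\leq\lambda_n/2$,
$$ |T(x)-T(x_*)-\beta_n\cdot(x-x_*)|\lesssim
\lambda_n\big(\|k_n\|_{q_+}+\|v_n\|_{L^q(D)}\big)=o(\lambda_n). $$
\end{enumerate}
\end{proposition}

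\begin{proof}
The first estimate follows from \eqref{eq_contr} and
$|b(k_n)|\lesssim\|k_n\|_{q_+}$. In $\Lambda_n^{-1}\Lambda_{n+2}D$ we have
$|t|\leq2\theta^2+O(\epsilon_0)<\theta/2$. Hence every point belongs to at most two
of the sets $\Lambda_nD_\theta$. As the $L^q$ norm is invariant,
$\sum_n\|v_n\|^q_{L^q(D_\theta)}\leq2\|v_0\|_{L^q(D)}^q$. Young's inequality
completes the proof of assertion 1.

For $j\geq n$, the linear part of $\Lambda_n^{-1}\Lambda_j$ has norm at most
$(2\theta)^{j-n}$. So the nested sets $\Lambda_nD$ shrink to a point
$z_\infty=(t_\infty,x_*)$. Its displacement in the $n$th chart is
$O(\sum_{j\geq n}(2\theta)^{j-n}d_j)=O(d_n)$. In particular,
$z_\infty\in\Lambda_nD$ for all $n$.

Given $z\in\Gamma(z_\infty)\cap\Lambda_0D$, let $n$ be the last index with
$z\in\Lambda_nD$. Then $z\in\Lambda_nD_\theta$ by the third part of
Proposition~\ref{prop_step}. If $t<t_\infty$, only finitely many $n$ occur for
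$z\in\Gamma(t,x_*)$. Thus the solution exists in each such cone. On the other hand,
$\Lambda_n^*\psi$ is $O(\epsilon_0)$--close to $U$ in $L^q(D_\theta)$. Therefore
$\|\psi\|_{L^q(\Gamma(z_\infty)\cap\Lambda_nD)}\gtrsim1$ for all $n$, and
$\psi\notin L^q(\Gamma(z_\infty))$. It follows that $t_\infty=T(x_*)$, which proves
assertion 2.

We now have $\ell_{\beta_n}\circ\Lambda_n=\lambda_n(s+O(d_n))$, so that
$\Lambda_n^*\psi_{\beta_n}=U+O(d_n)$ in $D_\theta$. Assertion 3 follows from the first
part of Proposition~\ref{prop_step}.

If $|x-x_*|\leq\lambda_n/2$, the vertical line through $x$ contains a point
$\Lambda_n(0,x_0)$ with $|x_0|\leq\frac12$. We restart the iteration at the $n$th
triple, once along this line and once along $\{x=x_*\}$. By assertions 1 and 2, both
blow up points have time coordinate $O(\|k_n\|_{q_+}+\|v_n\|_{L^q(D)})$ in the $n$th
chart. The difference of these coordinates is
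$$ \lambda_n^{-1}\gamma(\beta_n)\big(T(x)-T(x_*)-\beta_n\cdot(x-x_*)\big). $$
Finally, $\|v_n\|_{L^q(D)}\to0$ because the measure of $\Lambda_nD$ tends to zero.
\end{proof}

By assertions 1 and 3 and \eqref{eq_log}, a subset of $\Gamma(z_*)$ on which
$\ell_{\beta_n}\simeq\lambda_n$ meets only those $O_j$ with $|j-n|\lesssim1$. Let
$\beta$ and $\beta_n$ lie in a compact set $\mc C\subset\B^3$. It follows that
\begin{equation}
\label{eq_shell}
\mc E(\beta,\lambda)\lesssim_{\mc C}\dist(\beta,\beta_n)+\bar d_n,\qquad
\lambda_{n+1}\leq\lambda\leq\lambda_n,
\end{equation}
provided that the region in the definition of $\mc E$ lies in $\Lambda_0D$.
Together with assertion 4 this gives
\begin{equation}
\label{eq_limit}
\beta_n\to\beta\in\B^3\quad\Longrightarrow\quad
\nabla T(x_*)=\beta\ \mbox{ and }\ \lim_{\lambda\to0}\mc E(\beta,\lambda)=0.
\end{equation}

\subsection{Dependence on the data}

Unless stated otherwise, the iteration now starts from the initial triple
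\eqref{eq_init}, so that $v_n=\Lambda_n^*v_{\mb g}$.

\begin{lemma}
\label{lem_cont}
Let $\mb g_i,\mb g\in\mc U$, and suppose that $v_{\mb g_i}\to v_{\mb g}$ in
$L^{q_-}_{\rm loc}$. Then $\Lambda_n(\mb g_i)\to\Lambda_n(\mb g)$ for every $n$, and
$T_{\mb g_i}(x_*)\to T_{\mb g}(x_*)$. By \eqref{eq_lip}, this applies in particular
if $\mb g_i\to\mb g$ in $\mc B^2$.
\end{lemma}

\begin{proof}
Assume inductively that the $n$th charts converge and that the $k_n$ converge in
$L^{q_+}$. Then the $v_n$ converge in measure on $D$. By Lemma~\ref{lem_N}, the
solutions $\phi$ of Eq.~\eqref{eq_phi} converge in $L^{q_+}$. The coefficients $a$ and
$b$ converge, and hence so do the charts $\Lambda'$. Lemma~\ref{lem_N} and dominated
convergence show that the functions \eqref{eq_knew} converge in $L^{q_+}(D)$. Since
charts act strongly continuously on $L^{q_+}$, the induction is complete. Finally,
the center of $\Lambda_n$ is within $O((2\theta)^n)$ of $z_*$, uniformly on $\mc U$.
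\end{proof}

\section{The main theorems}
\label{sec_main}

In this section $p\geq3$ is real, $\delta=\delta(p)$ is sufficiently small, and
$\psi$ is the maximal solution of Eq.~\eqref{eq_wave} with data
$(c_p,\alpha c_p)+\mb g$.

\subsection{Orbital stability}

\begin{theorem}
\label{thm_orb}
Let $\mb g\in\mc U$, that is, let $\mb g$ be small in $H^{s_p}\times H^{s_p-1}(\R^3)$.
Then $\sup_x|T(x)-1|\lesssim\|\mb g\|_{\mc B^2}$. For each $x_*\in\R^3$ there is a
curve $\beta:\R\to\B^3$ with $\beta(\tau)=0$ for $\tau\leq0$ and with the following
properties.
\begin{enumerate}
\item Its hyperbolic speed is $O(\|\mb g\|_{\mc B^2})$ in
$L^q(\R)\cap L^\infty(\R)$.
\item For each $z\in\Gamma(z_*)$ there is exactly one $\tau=\tau(z)$ with
$\ell_{\beta(\tau)}(z)=e^{-\tau}$.
\item The modulated profile $\Psi(z):=\psi_{\beta(\tau(z))}(z)$ satisfies
$$ \|\psi-\Psi\|_{L^q(\Gamma(z_*))}\lesssim\|\mb g\|_{\mc B^2},\qquad
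\|\Psi\|_{L^q(\Gamma(z_*))}=\infty. $$
If $p>3$, then also $|\psi-v_{\mb g}-\Psi|\lesssim\|\mb g\|_{\mc B^2}\Psi$ a.e.\ in
$\Gamma(z_*)$.
\end{enumerate}
If $\mb g$ is even about $x_*$, for instance radial, then $\beta\equiv0$ and
$\Psi=\psi^{T(x_*)}$.
\end{theorem}

\begin{proof}
By Propositions~\ref{prop_v} and \ref{prop_it}, we have
$\|\bar d\|_{\ell^q}\lesssim\|\mb g\|_{\mc B^2}$ and $|T(x_*)-1|\lesssim d_0$. Put
$\tau_n:=n|\log\theta|$ and $\beta(\tau_n):=\beta_n$, and interpolate by geodesics.
The speed on $[\tau_n,\tau_{n+1}]$ is $O(d_n)$, which gives property 1. By
\eqref{eq_log}, the derivative of $\tau\mapsto\tau+\log\ell_{\beta(\tau)}(z)$ lies in
$[\frac12,\frac32]$. This gives property 2.

For $z\in O_n$, this function is $O(1)$ at $\tau_n$. Hence
$|\tau(z)-\tau_n|\lesssim1$, and \eqref{eq_log} yields
$\Psi=(1+O(d_n))\psi_{\beta_n}$ in $O_n$. Since
$\|\psi_{\beta_n}\|_{L^q(O_n)}\simeq1$, we obtain
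$\|\Psi\|_{L^q(O_n)}\simeq1$ and $\|\psi-\Psi\|_{L^q(O_n)}\lesssim\bar d_n$. We take
$q$th powers and sum over $n$. For $p>3$, \eqref{eq_contr} gives
$\|k_n\|_\infty\lesssim\|\mb g\|_{\mc B^2}$, and the pointwise bound follows from the
first part of Proposition~\ref{prop_step} with $m=\infty$.

If $\mb g$ is even about $x_*$, then by induction $v_n$ and $k_n$ are even in $x$.
Thus $b(k_n)=0$ by \eqref{eq_ab}.
\end{proof}

\subsection{Asymptotic stability}

\begin{theorem}
\label{thm_as}
\begin{enumerate}
\item If $\|\mb g\|_{\mc B^1}<\delta$, then $T\in C^1(\R^3)$. For all $x_*$,
$$ |\nabla T(x_*)|+\sup_{0<\lambda\leq1}\mc E(\nabla T(x_*),\lambda)
\lesssim\|\mb g\|_{\mc B^1},\qquad
\lim_{\lambda\to0}\mc E(\nabla T(x_*),\lambda)=0. $$
\item If $\mb g\in\mc U$ belongs to $H^{s_p+\omega}\times H^{s_p+\omega-1}$ with
$0<\omega<\alpha/6$, then $T\in C^{1,\omega}(\R^3)$, $\sup|\nabla T|<1$ and
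$\mc E(\nabla T(x_*),\lambda)=O(\lambda^\omega)$. No smallness in the higher norm is
required.
\end{enumerate}
In both cases $L_n$ converges and $\beta_n\to\nabla T(x_*)$.
\end{theorem}

\begin{proof}
1. As long as $\|L_n\|\leq2$, the set $\Lambda_nD$ lies in a ball of radius
$O(\theta^n)$. Then \eqref{eq_env} gives
$$ \|v_n\|_{L^{q_-}(D_\theta)}\lesssim\hat\mu_n:=
\sum_j\min\{2^j\theta^n,2^{-j}\theta^{-n}\}^\sigma\mu_j,\qquad
\sum_n\hat\mu_n\lesssim\|\mb g\|_{\mc B^1}. $$
By \eqref{eq_contr}, it follows that
$\sum_{j\leq n}\|k_j\|_{q_+}\lesssim\|\mb g\|_{\mc B^1}$, and so
$\|L_{n+1}\|\leq e^{C\delta}\leq2$. Hence the bound holds for all $n$. Consequently,
$d_n$ is dominated by a sequence that is independent of $x_*$ and has sum
$O(\|\mb g\|_{\mc B^1})$. Thus $L_n$ converges, uniformly in $x_*$, and
\eqref{eq_shell} and \eqref{eq_limit} give the assertions on $\mc E$ and $\nabla T$.
The term $o(\lambda_n)$ in Proposition~\ref{prop_it} is uniform in $x_*$, because
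$v_{\mb g}\in L^q$. So $T$ is uniformly differentiable, and therefore $C^1$.

2. Define $m\in(q,q_+)$ by $\alpha-4/m=\omega$. By \eqref{eq_S1} and \eqref{eq_lip}
we have $v_{\mb g}\in L^m$. Hence \eqref{eq_scale} gives
$\|v_n\|_{L^q(D)}+\bar d_n=O(\theta^{n\omega})$, uniformly in $x_*$. So $L_n$
converges at this rate, and the $\beta_n$ stay in a compact set independent of
$x_*$. Now \eqref{eq_shell} gives the decay of $\mc E$. By
Proposition~\ref{prop_it}, the remainder in the first order Taylor formula for $T$
is uniformly $O(|x-x_*|^{1+\omega})$, which means that $T\in C^{1,\omega}$.
\end{proof}

\subsection{Failure of asymptotic stability}

We first show that a perturbation at an arbitrarily high frequency can move the
limiting velocity in any prescribed direction. Theorem~\ref{thm_as} applies to
all Schwartz data in $\mc U$. By translation invariance we take $x_*=0$.

\begin{lemma}
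\label{lem_steer}
For each compact $\mc C\subset\B^3$ there are $\eta_0,C_1>0$ with the following
property. Let $\mb g\in\mc U$ be Schwartz with $\nabla T_{\mb g}(0)\in\mc C$. Let
$\beta^\sharp\in\B^3$ satisfy
$$ 0<\eta:=\dist(\nabla T_{\mb g}(0),\beta^\sharp)\leq\eta_0,\qquad
\|\mb g\|_{\mc B^2}+C_1\eta<\delta. $$
Then for all large $N$ there is a Schwartz pair $\mb f_N$, with Fourier support in
$\{C_1^{-1}\leq\theta^N|\xi|\leq C_1\}$, such that
$$ \|\mb f_N\|_{\mc B^1}\leq C_1\eta,\qquad
\dist(\nabla T_{\mb g+\mb f_N}(0),\beta^\sharp)\leq\eta/2. $$
\end{lemma}

\begin{proof}
Implicit constants may depend on $\mc C$, but not on $\mb g$. The symbol $o(1)$
refers to $N\to\infty$ with all other quantities fixed.

\emph{Step 1: Construction.} Let $\bar L:=\lim L_n(\mb g)$. Let $\bar b$ be the
velocity $\beta^\sharp$ as seen in the frame $\bar L$, so that $|\bar b|=\tanh\eta$,
and take $\varphi$ from Lemma~\ref{lem_wave}. For $T'\in[\frac12,\frac32]$ consider
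the free wave
$$ \varphi_N(z):=\theta^{-N\alpha}\varphi\big(\theta^{-N}\bar L^{-1}(z-(T',0))\big). $$
Since $\bar L$ ranges over a compact set, its data $\mb f_N$ at $t=0$ have the
required support and size. They depend continuously on $T'$. By
Lemma~\ref{lem_cont} and Theorem~\ref{thm_orb}, the map
$T'\mapsto T_{\mb g+\mb f_N}(0)$ is continuous from $[\frac12,\frac32]$ to itself. We
choose $T'$ to be a fixed point. The wave then focuses exactly at the blow up point
$z_*$. From now on, the iteration refers to the data $\mb g+\mb f_N$.

\emph{Step 2: Scales above the wavelength.} Put
$y:=v_{\mb g+\mb f_N}-v_{\mb g}$. By \eqref{eq_lip} we have
$v_{\mb g}\in L^{\bar q}$ and
$$ \|y\|_X\lesssim\eta,\qquad\|y\|_m\lesssim\eta\,\theta^{-N(\alpha-4/m)}
\quad(q_-\leq m\leq\bar q). $$
We use \eqref{eq_scale} with $m=q_-$ for $n\leq N$ and with $m=q_+$ for $n\geq N$.
Together with \eqref{eq_contr}, this gives
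$$ d_n\lesssim C_{\mb g}\theta^{\sigma n}+\eta\theta^{\sigma|n-N|},\qquad
\|k_n\|_{\bar q}\lesssim C_{\mb g}\theta^{\sigma n}+\eta. $$
Since $y\to0$ in $L^{q_-}$, Lemma~\ref{lem_cont} gives $L_{n_0}\to L_{n_0}(\mb g)$ for
each fixed $n_0$. Fix $K\in\mathbb N$ and put $n:=N-K$. We sum $d_j$ over
$n_0\leq j<n$, and let first $N$ and then $n_0$ tend to infinity. The result is
\begin{equation}
\label{eq_before}
\|\bar L^{-1}L_n-I\|+|\Lambda_n^{-1}z_*|+\|k_n\|_{q_+}
\lesssim\eta\theta^{\sigma K}+o(1),\qquad\|k_n\|_{\bar q}\lesssim\eta+o(1).
\end{equation}

\emph{Step 3: The perturbation in the $n$th chart.} In $D$ we have
$$ v_n=\Lambda_n^*\big[v_{\mb g}+\varphi_N+E(F(v_{\mb g}+y)-F(v_{\mb g}))\big], $$
and the argument of $E$ is $O(|v_{\mb g}|^{p-1}|y|+|y|^p)$. The functions
$v_{\mb g}$ and $E(|v_{\mb g}|^{p-1}|y|)$ are bounded in $L^{\bar q}(\Lambda_0D)$,
uniformly in $N$. For the second function this follows from \eqref{eq_local} if
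$p>3$, and from $E:L^{10/7}\to L^5$ and H\"older's inequality if $p=3$. By
\eqref{eq_scale}, both contribute $o(1)$ to $v_n$ in $L^{\bar q}(D)$. By
Lemma~\ref{lem_pot}, $E|y|^p$ contributes $O_K(\eta^p)$. Furthermore,
$$ \Lambda_n^*\varphi_N(z)=\theta^{-K\alpha}
\varphi\big(\theta^{-K}\bar L^{-1}L_n(z-\Lambda_n^{-1}z_*)\big). $$
So \eqref{eq_before} implies
$$ v_n=\theta^{-K\alpha}\varphi(\theta^{-K}\,\cdot)+O_K(\eta^2)+o(1)
\quad\mbox{in }L^{\bar q}(D). $$
We pass to the triple $(\Lambda_n,0,\hat k)$ given by \eqref{eq_absorb}. We have
$\|E(1_DF(v_n))\|_{\bar q}\lesssim\|v_n\|_{L^{\bar q}(D)}^p$. Thus
Lemma~\ref{lem_wave} and \eqref{eq_before} yield
$$ \|\hat k\|_{\bar q}\lesssim_K\eta+o(1),\qquad
b(\hat k)=\bar b+O(\eta\theta^{\sigma K})+O_K(\eta^2)+o(1). $$

\emph{Step 4: The limiting velocity.} We apply Proposition~\ref{prop_step} to this
triple, with a small number $\theta_1$ in place of $\theta$. This is allowed if
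$\eta_0$ is small in terms of $K$ and $\theta_1$. Then we continue with the usual
iteration. As $v=0$, the $d_j$ of this new iteration have sum
$O(\theta_1^{\alpha/6}\|\hat k\|_{q_+})$. Its velocities therefore converge, and by
\eqref{eq_limit} their limit is $\nabla T_{\mb g+\mb f_N}(0)$. It starts with the
velocity $b(\hat k)$ in the frame $L_n$, whereas $\beta^\sharp$ is the velocity
$\bar b$ in the frame $\bar L$. Hence
$$ \dist(\nabla T_{\mb g+\mb f_N}(0),\beta^\sharp)\leq
C\eta\theta^{\sigma K}+C_K\eta\,\theta_1^{\alpha/6}+C_K\eta^2+o(1). $$
We choose $K$, $\theta_1$ and $\eta_0$, in this order, so that each of the first
three terms is at most $\eta/8$.
\end{proof}

\begin{theorem}
\label{thm_inst}
Let $1<r\leq2$ and $x_*\in\R^3$, and give $\mc U\cap\mc B^r$ the topology of
$\mc B^r$.
\begin{enumerate}
\item For each nonempty open $O\subset\B^3$, the Schwartz data with
$\nabla T_{\mb g}(x_*)\in O$ are dense in $\mc U\cap\mc B^r$.
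\item For all $\mb g$ in a dense $G_\delta$ subset of $\mc U\cap\mc B^r$,
$$ 0=\liminf_{\lambda\to0}\mc E(\beta,\lambda)<\limsup_{\lambda\to0}
\mc E(\beta,\lambda)\qquad\mbox{for every }\beta\in\B^3. $$
For these $\mb g$ the blow up point is characteristic:
$$ \liminf_{x\to x_*}\frac{T(x)-T(x_*)}{|x-x_*|}=-1. $$
\end{enumerate}
\end{theorem}

\begin{proof}
1. Let $x_*=0$. Schwartz data are dense, so let $\mb g\in\mc U$ be Schwartz. Pick
$\beta\in O$, and let $l$ be the length of the geodesic from $\nabla T_{\mb g}(0)$ to
$\beta$. Let $\mc C$ be the closed $1$--neighborhood of this geodesic. We divide the
geodesic into $M$ equal parts by points $\beta^0,\dots,\beta^M=\beta$, where $M$ is
large.

Suppose that the current data have their limiting velocity within $l/M$ of
$\beta^i$. Lemma~\ref{lem_steer} with $\beta^\sharp=\beta^{i+1}$ and $\eta\leq2l/M$
produces data whose limiting velocity is within $l/M$ of $\beta^{i+1}$. (If $\eta=0$,
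nothing has to be done.) We choose the successive frequencies so far apart that each
$P_j$ sees at most one of the added terms. Every partial sum of these terms then has
$\mc B^r$ norm at most
$$ 2C_1l\,M^{1/r-1}. $$
This tends to zero because $r>1$, and it dominates the $\mc B^2$ norm. So for large
$M$ the lemma applies at each stage. The final data are as close to $\mb g$ as we
wish, and their limiting velocity lies in $O$.

2. For open $O\neq\emptyset$ and $n_0\in\mathbb N$, consider the set of $\mb g$ such
that $\beta_n(\mb g)\in O$ for some $n\geq n_0$. It is open by Lemma~\ref{lem_cont}.
It is dense by part 1 and Theorem~\ref{thm_as}. We intersect these sets over all
$n_0$ and over a countable base of sets $O$. By Baire's theorem we obtain a dense
$G_\delta$ set on which every $\beta\in\B^3$ is a limit point of $(\beta_n)$.

Since $\bar d_n\to0$, \eqref{eq_shell} gives
$\liminf_{\lambda\to0}\mc E(\beta,\lambda)=0$ for all $\beta$. If
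$\mc E(\beta,\lambda)\to0$ for some $\beta$, then $\mc E(\beta',\lambda)$ would have a
positive limit for each $\beta'\neq\beta$, a contradiction.

Finally, let $\beta\neq0$ and take a subsequence with $\beta_n\to\beta$. By the last
assertion of Proposition~\ref{prop_it}, the difference quotients of $T$ at
$x=x_*-\frac12\theta^n\beta/|\beta|$ tend to $-|\beta|$. We let $|\beta|\to1$ and recall
that $T$ is $1$--Lipschitz.
\end{proof}

\begin{remark}
Theorem~\ref{thm_inst} provides arbitrarily small data in $\mc B^r$ for which the
solution has no limiting profile in the family $\psi_\beta$. For $r>2$ the same
follows from the embedding $\mc B^2\subset\mc B^r$. So the index $1$ in
Theorem~\ref{thm_as} is optimal, and the modulation in Theorem~\ref{thm_orb} cannot
be removed. By part 1, even for smooth data the final velocity is not controlled by
the critical Sobolev norm.
\end{remark}

\begin{appendix}
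\section{Proof of Lemma \ref{lem_kato}}
\label{app_kato}

The $L^q$ bound is \eqref{eq_S1}, so we may assume that $p>3$. Fix $(t_0,x_0)$. For
$R\in2^{\mathbb Z}$ put
$$ \|f\|_{m,R}^m:=\int_{R\leq|y|<2R}|f(t_0-|y|,x_0-y)|^m\frac{dy}{|y|}. $$
Let $u_j:=P_ju_{\mb g}$. At each time, $u_j$ is reproduced by convolution with an
$L^1$--normalized Schwartz function at scale $2^{-j}$. The integral of the modulus
of this function over any sphere is $O(2^j)$. Hence, for every sphere
$\mathbb S\subset\R^3$,
$$ \int_{\mathbb S}|u_j(t)|^m\lesssim_m2^j\|u_j(t)\|_{L^m(\R^3)}^m. $$
In polar coordinates this gives
$$ \|u_j\|_{m,R}^m\lesssim_m\frac{2^j}R\int_{t_0-2R}^{t_0-R}
\|u_j(t)\|_{L^m(\R^3)}^m\,dt. $$
We insert \eqref{eq_S2}, with $(m_1,m_2)=(\infty,2)$ if $m=2$ and with $m_1=m_2=m$ if
$m\geq4$. We obtain
$$ \|u_j\|_{2,R}\lesssim2^{j(\alpha-1)}\mu_j,\qquad
\|u_j\|_{m,R}\lesssim_m(2^jR)^{-1/m}2^{j(\alpha-2/m)}\mu_j\quad(m\geq4). $$
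Since $p-1=2/\alpha>2$, these bounds and H\"older's inequality imply
$\|u_j\|_{p-1,R}\lesssim(2^jR)^{-\sigma}\mu_j$ for $2^jR\geq1$. On the other hand,
$\|u_j\|_\infty\lesssim2^{j\alpha}\mu_j$ gives
$\|u_j\|_{p-1,R}\lesssim(2^jR)^\alpha\mu_j$. By Young's inequality for sequences,
$$ E(|u_{\mb g}|^{p-1})(t_0,x_0)\lesssim
\sum_R\Big(\sum_j\min\{2^jR,(2^jR)^{-1}\}^\sigma\mu_j\Big)^{p-1}
\lesssim\|\mu\|_{\ell^{p-1}}^{p-1}\leq\|\mb g\|_{\mc B^2}^{p-1}, $$
uniformly in $(t_0,x_0)$. \qed
\end{appendix}

\begin{thebibliography}{99}
\small

\bibitem{BG} M.~Beceanu and M.~Goldberg, Strichartz estimates and maximal operators
for the wave equation in $\R^3$, \emph{J. Funct. Anal.} 266 (2014), 1476--1510.

\bibitem{BS} M.~Beceanu and A.~Soffer, A positivity criterion for the wave equation
and global existence of large solutions, arXiv:1605.07713.

\bibitem{BCT} P.~Bizo\'n, T.~Chmaj and Z.~Tabor, On blowup for semilinear wave
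equations with a focusing nonlinearity, \emph{Nonlinearity} 17 (2004), 2187--2201.

\bibitem{Br} B.~Bringmann, Stable blowup for the focusing energy critical nonlinear
wave equation under random perturbations, arXiv:2002.07352.

\bibitem{CF} L.~Caffarelli and A.~Friedman, The blow-up boundary for nonlinear wave
equations, \emph{Trans. Amer. Math. Soc.} 297 (1986), 223--241.

\bibitem{D10} R.~Donninger, Nonlinear stability of self-similar solutions for
semilinear wave equations, \emph{Comm. Partial Differential Equations} 35 (2010),
669--684.

\bibitem{D17} R.~Donninger, Strichartz estimates in similarity coordinates and stable
blowup for the critical wave equation, \emph{Duke Math. J.} 166 (2017), 1627--1683.

\bibitem{DR} R.~Donninger and Z.~Rao, Blowup stability at optimal regularity for the
critical wave equation, \emph{Adv. Math.} 370 (2020), 107219.

\bibitem{DS12} R.~Donninger and B.~Sch\"orkhuber, Stable self-similar blow up for
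energy subcritical wave equations, \emph{Dyn. Partial Differ. Equ.} 9 (2012), 63--87.

\bibitem{DS14} R.~Donninger and B.~Sch\"orkhuber, Stable blow up dynamics for energy
supercritical wave equations, \emph{Trans. Amer. Math. Soc.} 366 (2014), 2167--2189.

\bibitem{DS16} R.~Donninger and B.~Sch\"orkhuber, On blowup in supercritical wave
equations, \emph{Comm. Math. Phys.} 346 (2016), 907--943.

\bibitem{GNT} S.~Gustafson, K.~Nakanishi and T.-P.~Tsai, Asymptotic stability,
concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and
Schr\"odinger maps on $\R^2$, \emph{Comm. Math. Phys.} 300 (2010), 205--242.

\bibitem{H} J.~Harmse, On Lebesgue space estimates for the wave equation,
\emph{Indiana Univ. Math. J.} 39 (1990), 229--248.

\bibitem{KL} I.~Kadar and W.~Li, Scattering and stability for ODE-type blow-up
surfaces for focusing nonlinear wave equations, arXiv:2602.02715.

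\bibitem{KT} M.~Keel and T.~Tao, Endpoint Strichartz estimates, \emph{Amer. J. Math.}
120 (1998), 955--980.

\bibitem{LS} H.~Lindblad and C.~D.~Sogge, On existence and scattering with minimal
regularity for semilinear wave equations, \emph{J. Funct. Anal.} 130 (1995), 357--426.

\bibitem{MZ07} F.~Merle and H.~Zaag, Existence and universality of the blow-up profile
for the semilinear wave equation in one space dimension, \emph{J. Funct. Anal.} 253
(2007), 43--121.

\bibitem{MZ15} F.~Merle and H.~Zaag, On the stability of the notion of
non-characteristic point and blow-up profile for semilinear wave equations,
\emph{Comm. Math. Phys.} 333 (2015), 1529--1562.

\bibitem{MZ16} F.~Merle and H.~Zaag, Dynamics near explicit stationary solutions in
similarity variables for solutions of a semilinear wave equation in higher dimensions,
\emph{Trans. Amer. Math. Soc.} 368 (2016), 27--87.

\bibitem{Ob} D.~M.~Oberlin, Convolution estimates for some distributions with
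singularities on the light cone, \emph{Duke Math. J.} 59 (1989), 747--757.

\bibitem{O24} M.~Ostermann, Stable blowup for focusing semilinear wave equations in all
dimensions, \emph{Trans. Amer. Math. Soc.} 377 (2024), 4727--4778.

\bibitem{W23} D.~Wallauch, Strichartz estimates and blowup stability for energy
critical nonlinear wave equations, \emph{Trans. Amer. Math. Soc.} 376 (2023),
4321--4360.

\bibitem{W24} D.~Wallauch, On Strichartz estimates and optimal blowup stability of
supercritical wave equations, arXiv:2411.15939.

\end{thebibliography}

\end{document}
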